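\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\tb}{\mathrm{tb}}
\newcommand{\rot}{\mathrm{rot}}
\newcommand{\slk}{\mathrm{sl}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}

\title{On Legendrian knots that attain the slice genus bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that if a Legendrian knot $\Lambda$ in $(S^3,\xi_{std})$ satisfies $\tb(\Lambda)=2g_4(\Lambda)-1$, where $g_4$ is the smooth slice genus, then $\Lambda$ has an oriented normal ruling of genus $g_4(\Lambda)$. Hence its Chekanov--Eliashberg algebra has an augmentation, and the HOMFLY and Kauffman bounds on $\tb$ are sharp, just as if $\Lambda$ had an exact Lagrangian filling. In particular, every smoothly slice Legendrian knot with $\tb=-1$ has a graded augmentation. The proof bounds the lowest part of the $\mathfrak{sl}_N$ homology of any Legendrian link, for large $N$, by a sum over its oriented rulings.
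\end{abstract}

\section{Introduction}

Equality in a Bennequin-type inequality is expected to force structure on a knot. For transverse knots and the Seifert genus this is now understood. Li and Wan \cite{LW} showed that a non-trivial knot with $\overline{\slk}=2g-1$ has a Legendrian representative with $\tb=0$, and Iida and Suzuki \cite{IS} proved that such a knot is strongly quasi-positive. For Legendrian knots and the slice genus, the expected structure is a Lagrangian filling \cite{Cha,HS,CNS,BZ}. In this paper we show that equality alone produces the normal ruling and the augmentation that an exact filling would provide.

We begin by fixing notation. All links are oriented, and Legendrian links lie in the standard contact $\mathbb{R}^3\subset S^3$. We write $g(K)$ and $g_4(K)$ for the Seifert genus and the smooth slice genus of a knot $K$. We write $\overline{\tb}(K)$ and $\overline{\slk}(K)$ for its maximal Thurston--Bennequin and self-linking numbers. The HOMFLY polynomial $P_K(a,z)$ is normalized by $aP_{+}-a^{-1}P_{-}=zP_{0}$ and $P_{\rm unknot}=1$. The slice-Bennequin inequality \cite{Rud} and the HOMFLY bound read
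\begin{equation}\label{eq: bounds}
\overline{\tb}(K)\le \overline{\slk}(K)\le 2g_4(K)-1,\qquad \overline{\tb}(K)\le\overline{\slk}(K)\le -\deg_aP_K-1 .
\end{equation}
Oriented normal rulings and their genera are recalled in Section \ref{subsec: rulings}.

\begin{thm}\label{thm: main}
If $\Lambda$ is a Legendrian knot with $\tb(\Lambda)=2g_4(\Lambda)-1$, then every generic front of $\Lambda$ has an oriented normal ruling of genus $g_4(\Lambda)$. In particular, the Chekanov--Eliashberg algebra of $\Lambda$ has a $\mathbb{Z}/2$-graded augmentation.
\end{thm}

\begin{rem}
The hypothesis cannot be weakened to $\tb-\rot=2g_4-1$. A negatively stabilized unknot satisfies this equation and has no ruling.
\end{rem}

If $\Lambda$ bounds an orientable exact Lagrangian surface in $B^4$, then $\tb(\Lambda)=2g_4(\Lambda)-1$ by Chantraine \cite{Cha}. In that case $\Lambda$ has an augmentation by \cite{EHK}, and hence a ruling by \cite{FI,Sab}. Rulings have also been constructed from special diagrams, such as positive or $+$adequate ones \cite{HS,Kal}. Theorem \ref{thm: main} needs only a smooth surface, which is not assumed to be ribbon or symplectic. To our knowledge, its conclusion was not known even when $\tb(\Lambda)=2g(\Lambda)-1$.

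For slice knots the ruling is automatically graded. Read in the contrapositive, the next statement says that Legendrian contact homology obstructs smooth sliceness.

\begin{cor}\label{cor: slice}
If $\Lambda$ is smoothly slice and $\tb(\Lambda)=-1$, then $\Lambda$ has a $\mathbb{Z}$-graded normal ruling and a $\mathbb{Z}$-graded augmentation.
\end{cor}

\begin{proof}
Theorem \ref{thm: main} gives a ruling of genus zero. The graph with a vertex for each ruling disk and an edge for each switch is then a tree. Label the lower path of each disk $D$ by an integer $m_D$ and the upper path by $m_D+1$. Since the graph is a tree, we can choose the $m_D$ so that the two paths meeting at any switch have the same label. The labels form a Maslov potential in which every switch has degree zero. Now apply Theorem \ref{thm: Fuchs}.
\end{proof}

Combining Theorem \ref{thm: main} with Rutherford's theorem (Theorem \ref{thm: Rutherford}) gives a statement about smooth knot types.

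\begin{cor}\label{cor: polynomials}
Suppose $\overline{\tb}(K)=2h-1$, where $h=g_4(K)$. Then the coefficient of $a^{-2h}z^{2h}$ in $P_K$ is positive, and the HOMFLY and Kauffman bounds on $\overline{\tb}(K)$ are both sharp. This applies in particular whenever $\overline{\tb}(K)=2g(K)-1$.
\end{cor}

Hayden and Sabloff \cite{HS} conjectured that a knot type has an exact orientable Lagrangian filling if and only if it is quasi-positive and the HOMFLY bound on $\overline{\tb}$ is sharp. We can now replace the second condition by a geometric one.

\begin{cor}\label{cor: HS}
If $K$ is quasi-positive, then the HOMFLY bound on $\overline{\tb}(K)$ is sharp if and only if $\overline{\tb}(K)=2g_4(K)-1$.
\end{cor}

\begin{proof}
One direction is Corollary \ref{cor: polynomials}. If the HOMFLY bound is sharp, then $\overline{\tb}(K)=\overline{\slk}(K)$ by \eqref{eq: bounds}, and $\overline{\slk}(K)=2g_4(K)-1$ for quasi-positive knots \cite{Rud}.
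\end{proof}

For example, the strongly quasi-positive knot of Stoimenow discussed in \cite[Section 4]{HS} has $2g_4-1=7$, while its HOMFLY bound is $9$. Hence it has $\overline{\tb}\le 6$.

\begin{rem}
We do not construct an embedded Lagrangian surface, and we do not compute the linearized homology of the augmentation. So the Hayden--Sabloff conjecture itself is not settled here. What we prove is that the existence of rulings or augmentations can never obstruct the fillability of a Legendrian knot with $\tb=2g_4-1$.
\end{rem}

The slice genus enters only through the concordance invariants $s_N$ of Lobb and Wu, which satisfy $s_N\le 2(N-1)g_4$. Theorem \ref{thm: main} is a special case of the following.

\begin{thm}\label{thm: sN}
Let $\Lambda$ be a Legendrian knot such that $s_N(\Lambda)\le (N-1)(\tb(\Lambda)+1)$ for infinitely many $N$. Then every generic front of $\Lambda$ has an oriented normal ruling of genus $\frac12(\tb(\Lambda)+1)$.
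\end{thm}

For instance, all slice-torus invariants agree on squeezed knots \cite{FLL}. So Theorem \ref{thm: sN} applies to any squeezed Legendrian knot with $\tb=2\tau-1$, where $\tau$ is the Heegaard Floer invariant.

Behind these results is an inequality for arbitrary Legendrian links. Let $\K_N(L)=\sum_{i,j} t^iq^j\dim H_N^{i,j}(L)$ be the Poincar\'e polynomial of unreduced $\mathfrak{sl}_N$ homology, with the conventions of Section \ref{subsec: KR}. Put
\begin{equation}\label{eq: bracket}
\br{\Lambda}_N=(tq^N)^{-\tb(\Lambda)}\,\K_N(\Lambda),\qquad \br{\Lambda}=\limsup_{N\to\infty}\,\br{\Lambda}_N .
\end{equation}
The limit superior, and every inequality between series below, is taken coefficient by coefficient.

\begin{thm}\label{thm: inequality}
Let $\Lambda$ be a Legendrian link, given by a generic front with $c$ right cusps. Then
\[
\br{\Lambda}\ \le\ \sum_{\rho}\,(tq)^{c-s(\rho)}\,\frac{(1+tq^2)^{s(\rho)}}{(1-q^2)^{c}},
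\]
where $\rho$ runs over the oriented normal rulings and $s(\rho)$ is the number of switches. Moreover, $\br{\Lambda}\ne0$ if and only if the front has an oriented normal ruling.
\end{thm}

This is a categorified form of Rutherford's theorem \cite{Rut}. The closest earlier result we know is due to Shende, Treumann and Zaslow \cite{STZ}. For closures of positive braids, they related the corresponding part of triply graded homology to a moduli space of sheaves that is stratified by rulings. Theorem \ref{thm: inequality} also has a consequence for ribbon concordance.

\begin{cor}\label{cor: ribbon}
Suppose there is a ribbon concordance from $K_0$ to $K_1$, and the HOMFLY bound on $\overline{\tb}(K_0)$ is sharp. Then $\overline{\tb}(K_1)\le\overline{\tb}(K_0)$. If equality holds, then the HOMFLY bound on $\overline{\tb}(K_1)$ is sharp as well.
\end{cor}

\vspace{0.2in}
\noindent
{\bf Strategy of the proofs}. A slice surface of genus $h$ forces $H_N^{0,j}\neq 0$ for some $j\le (N-1)(2h-1)$. When $\tb=2h-1$, this class is seen by $\br{\Lambda}$. Its bidegree can occur on the right side of Theorem \ref{thm: inequality} only through a ruling of genus $h$. So the work lies in Theorem \ref{thm: inequality}.

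Rutherford proves his formula by an induction on fronts using the skein relation, and Ng \cite{Ng} adapted that induction to bound $\tb$ by homological invariants. For homology the skein relation becomes a pair of inequalities, so terms that cancel in the polynomial may survive. We therefore need a computation in which nothing cancels.

We scan the front from left to right. To each partial ruling $\mu$ we assign a tangle $M_\mu$, a minimal diagram of the matching $\mu$ with all crossings negative. We show that appending a cusp or a crossing to $M_\mu$ reproduces the rules defining a normal ruling, up to terms that disappear as $N\to\infty$. Partial rulings are used as a basis for Legendrian tangles in a similar way in \cite{Hai}.

The main difficulty is that $M_\mu$ is not well defined up to isotopy, because the third Reidemeister move fails for a cyclically oriented triangle of negative crossings. We reduce this move to a valid one by inserting a clasp, much as in \cite{Pol}. A simultaneous induction shows that the error terms vanish.

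\vspace{0.2in}
\noindent
{\bf Organization}. Section \ref{sec: prelim} collects the facts we use about rulings and Khovanov--Rozansky homology. In Section \ref{sec: construct} we extend $\br{\cdot}$ to a larger class of diagrams and construct the tangles $M_\mu$. We then prove Theorem \ref{thm: inequality}, and deduce Theorems \ref{thm: sN} and \ref{thm: main} and Corollary \ref{cor: ribbon}.

\section{Preliminary}\label{sec: prelim}

\subsection{Fronts and rulings}\label{subsec: rulings}

We read a front from left to right, and number the strands on a generic vertical line from top to bottom. A strand has sign $+$ if it is oriented to the right, and sign $-$ otherwise. A generic front is then a word in the following letters, with the signs suppressed from the notation.
\begin{itemize}
\item $L_i$ is a left cusp creating strands in positions $i,i+1$.
\item $R_i$ is a right cusp joining the strands in positions $i,i+1$.
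\item $X_i$ is a crossing of the strands in positions $i,i+1$, with the descending strand on top.
\end{itemize}
The crossing $X_i$ is positive if its two strands have equal signs, and negative otherwise. The number $\tb$ is the writhe minus the number of right cusps.

\begin{defn}
A {\bf state} $\mu$ is a finite sequence of signs together with a partition of its positions into pairs, called {\bf chords}, each containing one $+$ and one $-$. We write $\mu(i)$ for the partner of $i$. Two chords are {\bf linked} if exactly one end of the first lies between the ends of the second. We write $s_i\mu$ for the state obtained by exchanging positions $i$ and $i+1$.
\end{defn}

Suppose $i$ and $i+1$ lie on different chords. Then passing from $\mu$ to $s_i\mu$ changes whether these two chords are linked, and affects no other pair of chords.

\begin{defn}[\cite{PC,Fu}]\label{defn: ruling}
An {\bf oriented normal ruling} of a front assigns a state to each gap between consecutive letters, with the signs given by the front, subject to the following rules. Here $\mu$ is the state just before the letter.
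\begin{enumerate}[(1)]
\item At $L_i$, the chord $\{i,i+1\}$ is inserted.
\item At $R_i$, the pair $\{i,i+1\}$ must be a chord of $\mu$, and it is deleted.
\item At $X_i$, the pair $\{i,i+1\}$ must not be a chord of $\mu$, and the next state is $s_i\mu$ or $\mu$. The second option is called a {\bf switch}. It is allowed only if the two strands have equal signs and their chords are not linked.
\end{enumerate}
\end{defn}

The chords of a ruling $\rho$ sweep out $c$ disks, where $c$ is the number of right cusps. Joining these disks by a half-twisted band at each switch gives an abstract oriented surface bounded by the link. Its Euler characteristic is $\chi(\rho)=c-s(\rho)$. For a knot, the {\bf genus} of $\rho$ is $\frac12(1-\chi(\rho))$. We call $\rho$ {\bf $\mathbb{Z}$-graded} if there is an integer-valued Maslov potential in which all switches have degree zero. Dropping all conditions on signs gives the notion of an ungraded normal ruling.

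\begin{thm}[\cite{Rut}]\label{thm: Rutherford}
For a Legendrian link $\Lambda$, the coefficient of $a^{-\tb(\Lambda)-1}$ in $P_\Lambda(a,z)$ is $\sum_\rho z^{1-\chi(\rho)}$, summed over the oriented normal rulings of any generic front. Thus $\tb(\Lambda)$ attains the HOMFLY bound if and only if there is an oriented normal ruling. It attains the Kauffman bound if and only if there is an ungraded normal ruling.
\end{thm}

\begin{thm}[\cite{Fu}]\label{thm: Fuchs}
If a Legendrian knot has an oriented (respectively $\mathbb{Z}$-graded) normal ruling, then its Chekanov--Eliashberg algebra has a $\mathbb{Z}/2$-graded (respectively $\mathbb{Z}$-graded) augmentation to $\mathbb{F}_2$.
\end{thm}

\subsection{Khovanov--Rozansky homology}\label{subsec: KR}

For $N\ge2$, let $H_N(L)$ be the unreduced $\mathfrak{sl}_N$ homology of $L$ over $\mathbb{C}$ \cite{KR}. Let $D_+$, $D_-$, $D_0$ and $D_\times$ be diagrams that differ at one place, where they have a positive crossing, a negative crossing, the oriented smoothing and a wide edge. By construction, the complexes of $D_\pm$ are mapping cones
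\begin{equation}\label{eq: cones}
\begin{aligned}
C_N(D_+)&=\big(\,q^{N-1}C_N(D_0)\longrightarrow tq^{N}C_N(D_\times)\,\big),\\
C_N(D_-)&=\big(\,t^{-1}q^{-N}C_N(D_\times)\longrightarrow q^{1-N}C_N(D_0)\,\big).
\end{aligned}
\end{equation}
Here $t$ and $q$ shift the homological and quantum gradings. For $N=2$ this is Khovanov's convention, and the conventions of the papers cited below differ from it only by signs of gradings.

The homological support of $H_N(L)$ is bounded by the number of crossings of any diagram. We have $\K_N(\emptyset)=1$, and for the unknot $U$,
\begin{equation}\label{eq: unknot}
\K_N(L\sqcup U)=q^{1-N}(1+q^2+\dots+q^{2N-2})\,\K_N(L).
\end{equation}
The graded Euler characteristic is
\begin{equation}\label{eq: Euler}
\K_N(L)\big|_{t=-1}=\frac{a-a^{-1}}{z}\,P_L(a,z),\qquad\text{where } a=q^{-N},\ z=q^{-1}-q.
\end{equation}

\begin{lem}\label{lem: skein}
If $(L_+,L_-,L_0)$ is a skein triple of links, then
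\begin{align*}
\K_N(L_+)&\le t^2q^{2N}\,\K_N(L_-)+(q^{N-1}+tq^{N+1})\,\K_N(L_0),\\
\K_N(L_-)&\le t^{-2}q^{-2N}\,\K_N(L_+)+(q^{1-N}+t^{-1}q^{-N-1})\,\K_N(L_0).
\end{align*}
\end{lem}

\begin{proof}
Write $\K_+,\K_-,\K_0,\K_\times$ for the Poincar\'e polynomials of the four complexes in \eqref{eq: cones}. The long exact sequences of the two cones give
\begin{align*}
\K_+&\le q^{N-1}\K_0+tq^N\K_\times, & q^N\K_\times&\le q^{N-1}\K_0+t^{-1}\K_+,\\
\K_-&\le q^{1-N}\K_0+t^{-1}q^{-N}\K_\times, & q^{-N}\K_\times&\le q^{1-N}\K_0+t\,\K_- .
\end{align*}
Substitute the fourth inequality into the first, and the second into the third.
\end{proof}

We use two further results. The first is a homological version of the Morton--Franks--Williams inequality.

\begin{thm}[\cite{Wu1}]\label{thm: Wu}
Let $L$ be the closure of a braid with $b$ strands and writhe $w$. There is a constant $C$, depending on the braid but not on $N$, such that $H_N^{i,j}(L)=0$ for $j<(N-1)(w-b)-C$.
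\end{thm}

The second comes from the spectral sequence from $H_N(K)$ to Gornik's deformation.

\begin{thm}[\cite{Wu2,Lo1,Lo2}]\label{thm: Lobb}
For every knot $K$ and every $N\ge 2$, there is an even integer $s_N(K)$ such that
\[
H_N^{0,\;s_N(K)-N+1}(K)\ne0\qquad\text{and}\qquad |s_N(K)|\le 2(N-1)g_4(K).
\]
Moreover, $s_N/(2N-2)$ is a slice-torus invariant.
\end{thm}

\section{Constructing rulings}\label{sec: construct}

\subsection{Generalized fronts}

We add one more letter $\bar X_i$, the crossing opposite to $X_i$. \emph{It is allowed only when the strands in positions $i,i+1$ have equal signs.} Thus $\bar X_i$ is always a negative crossing. We write $Y_i$ for the negative crossing available at positions $i,i+1$. So $Y_i=\bar X_i$ if the signs are equal, and $Y_i=X_i$ if they are opposite.

From now on a {\bf word} may contain all four letters. A word is {\bf closed} if it begins and ends with no strands. A closed word $\Lambda$ is a diagram of an oriented link. We define $\tb(\Lambda)$ to be its writhe minus its number of right cusps, and define $\br{\Lambda}_N$ and $\br{\Lambda}$ by \eqref{eq: bracket}. For now the coefficients of $\br{\Lambda}$ are allowed to be infinite. Note that $\br{\Lambda}$ depends only on the smooth link type and the number $\tb(\Lambda)$.

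We use two families of triples $(\Lambda_+,\Lambda_-,\Lambda_0)$ of closed words:
\begin{align}
&(WX_iV,\ \ W\bar X_iV,\ \ WV) &&\text{if the signs at $i,i+1$ after $W$ are equal,}\label{eq: S1}\\
&(WV,\ \ WX_iX_iV,\ \ WR_iL_iV) &&\text{if they are opposite.}\label{eq: S2}
\end{align}
In both cases the underlying links form a skein triple. For \eqref{eq: S2}, changing one crossing of the negative clasp $X_iX_i$ undoes the clasp, while smoothing that crossing gives $R_iL_i$ with a kink. In both cases we also have $\tb(\Lambda_+)-1=\tb(\Lambda_0)=\tb(\Lambda_-)+1$. So Lemma \ref{lem: skein} becomes
\begin{equation}\label{eq: skein}
\begin{aligned}
\br{\Lambda_+}_N&\le\br{\Lambda_-}_N+(t^{-1}q^{-1}+q)\,\br{\Lambda_0}_N,\\
\br{\Lambda_-}_N&\le\br{\Lambda_+}_N+(tq+q^{-1})\,\br{\Lambda_0}_N .
\end{aligned}
\end{equation}
The multipliers do not depend on $N$, so the same inequalities hold for $\br{\cdot}$. In particular,
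\begin{equation}\label{eq: equal}
\br{\Lambda_0}=0\quad\Longrightarrow\quad\br{\Lambda_+}=\br{\Lambda_-}.
\end{equation}

\begin{lem}\label{lem: basic}
Let $\Lambda$ be a closed word.
\begin{enumerate}[(1)]
\item There is a constant $C$ such that, for all $N$, every monomial $t^iq^j$ of $\br{\Lambda}_N$ has $|i|\le C$ and $j\ge -C$.
\item If $\Lambda$ contains one of the subwords $L_iX_i$, $X_iR_i$, $L_iR_{i+1}$ or $L_{i+1}R_i$, then $\br{\Lambda}=0$.
\item If $\Lambda=WL_iR_iV$, then $\br{\Lambda}\le \dfrac{tq}{1-q^2}\,\br{WV}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The bound on $i$ is clear. For the bound on $j$, we induct on the number of letters $\bar X$. The second inequality of \eqref{eq: skein}, applied to \eqref{eq: S1}, reduces us to the case of a genuine front.

The rotation $(x,y,z)\mapsto(x,-y,-z)$ preserves the oriented link type and $\tb$, and negates $\rot$. So we may assume $\rot(\Lambda)\le0$. The positive transverse push-off then has $\slk=\tb-\rot\ge\tb$. By \cite{Ben} it is transversely isotopic to a closed braid, and this braid has $w-b=\slk$. Now apply Theorem \ref{thm: Wu}.

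(2) Each listed subword is a negative kink or a zigzag. Removing it gives a closed word $\Lambda'$ for the same link with $\tb(\Lambda')=\tb(\Lambda)+1$. Hence $\br{\Lambda}_N=tq^N\br{\Lambda'}_N$. By (1) applied to $\Lambda'$, any fixed coefficient of this polynomial vanishes for large $N$.

(3) The subword $L_iR_i$ is a split unknot, and it lowers $\tb$ by one. By \eqref{eq: unknot},
\[
\br{\Lambda}_N=tq\,(1+q^2+\dots+q^{2N-2})\,\br{WV}_N .
\]
By (1), each fixed coefficient on the right is a sum of terms from a finite list independent of $N$. So we may pass to the limit superior.
\end{proof}

\begin{defn}
Let $W$ and $W'$ be words that begin with no strands and end with the same sequence of signs. They are {\bf equivalent}, written $W\sim W'$, if $\br{WV}=\br{W'V}$ for every word $V$ that closes them. We call $W$ {\bf null} if $\br{WV}=0$ for every such $V$.
\end{defn}

Both properties persist when letters are appended on the right. Two words are equivalent if they represent isotopic tangles and have the same writhe and the same number of right cusps. Applying \eqref{eq: equal} to \eqref{eq: S2} gives the following {\bf clasp rule}:
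\begin{equation}\label{eq: clasp}
WR_iL_i\ \text{ null}\quad\Longrightarrow\quad WX_iX_i\sim W .
\end{equation}
Its hypothesis holds in particular when $WR_i$ is null.

\subsection{Reduced words}

Consider a word in the letters $L_i$ and $Y_i$ that begins with no strands. Following its arcs determines a state after each letter.

\begin{defn}
Such a word is {\bf reduced} if each letter $Y_i$ is applied to a state in which $i$ and $i+1$ lie on two different chords that are not linked. If its final state is $\mu$, we call it a reduced word for $\mu$.
\end{defn}

Every reduced word for $\mu$ has the same length $\ell(\mu)$, namely the number of chords plus the number of linked pairs of chords.

We call $i$ a {\bf descent} of $\mu$ if either $\{i,i+1\}$ is a chord, or $i$ and $i+1$ lie on linked chords. In the first case, let $\mu/i$ be the state with that chord deleted, and call $L_i$ the letter at $i$. In the second case, let $\mu/i=s_i\mu$, and call $Y_i$ the letter at $i$. The reduced words for a non-empty state $\mu$ are exactly those obtained by choosing a descent $i$, choosing a reduced word for $\mu/i$, and appending the letter at $i$.

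\begin{lem}\label{lem: descent}
Let $\{p,p'\}$ be a chord of $\mu$ with $p'>p+1$. Then $\mu$ has a descent in $[p,p'-2]$ and a descent in $[p+1,p'-1]$.
\end{lem}

\begin{proof}
Let $j\ge p$ be the largest position with $j<\mu(j)\le p'$. It exists because $p$ qualifies. If $j=p'-1$, then $\mu(j)=p'$, so $j=p$, contrary to assumption. Hence $j\le p'-2$.

If $\mu(j)=j+1$, then $j$ is a descent. Otherwise $j+1$ lies between $j$ and $\mu(j)$, while the maximality of $j$ shows that $\mu(j+1)$ does not. So the two chords are linked, and again $j$ is a descent. The second claim follows by reversing the order of the positions.
\end{proof}

In particular, every non-empty state has a descent, so every state has a reduced word. The next proposition is the key step.

\begin{prop}\label{prop: reduced}
Let $\mu$ be a state.
\begin{enumerate}[(A)]
\item Any two reduced words for $\mu$ are equivalent.
\item Let $W$ be a reduced word for $\mu$. If positions $i,i+1$ have opposite signs and do not form a chord, then $WR_i$ is null.
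\end{enumerate}
\end{prop}

\begin{proof}
We prove both statements together by induction on $\ell(\mu)$. There is nothing to prove for the empty state.

\medskip
\noindent{\bf Proof of (A).} By induction, the equivalence class of a reduced word for $\mu$ depends only on the descent at which its last letter occurs. Given descents $i<j$, it therefore suffices to find one reduced word ending at $i$ and one ending at $j$ that are equivalent.

{\bf Case 1}. Suppose $j\ge i+2$ and $\{i,j\}$ is not a chord. If the same two chords passed through both $\{i,i+1\}$ and $\{j,j+1\}$, they would be linked, and this would make $\{i,j\}$ a chord. So this does not happen, and each of the two descents survives the removal of the other. Take a reduced word for the state with both removed, and append the two letters in either order. The resulting reduced words differ by a planar isotopy.

{\bf Case 2}. Suppose $j=i+1$ and $\{i,i+2\}$ is a chord. Let $W$ be a reduced word for the state with this chord deleted. Then $WL_{i+1}Y_i$ and $WL_iY_{i+1}$ are reduced words for $\mu$. In each, the new arc crosses the same strand once, negatively. So they differ by a planar isotopy.

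{\bf Case 3}. Suppose $j=i+1$ and $\{i,i+2\}$ is not a chord. A chord with adjacent ends is linked with no other chord. Since $i$ and $i+1$ are both descents, the positions $i,i+1,i+2$ therefore lie on three different chords.

Order the remaining positions cyclically, starting just after $i+2$. Two of the three chords are linked exactly when their far ends occur in the same order as their near ends. The first is linked with the second and the second with the third, so all three are pairwise linked. Reversing the three positions gives a state $\nu$ in which they are pairwise unlinked.

Let $W$ be a reduced word for $\nu$. To lighten the notation, write $1,2$ for the indices $i,i+1$. Then $WY_1Y_2Y_1$ and $WY_2Y_1Y_2$ are reduced words for $\mu$, and we must show that they are equivalent.

If the three signs do not alternate, the two words differ by one of the braid relations
\[
\bar X_1\bar X_2\bar X_1=\bar X_2\bar X_1\bar X_2,\qquad
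\bar X_1X_2X_1=X_2X_1\bar X_2,\qquad
X_1X_2\bar X_1=\bar X_2X_1X_2,
\]
and we are done. Suppose the signs alternate. Then the two words are $WA$ and $WB$, where
\[
A=X_1\bar X_2X_1,\qquad B=X_2\bar X_1X_2 .
\]
Since $\ell(\nu)<\ell(\mu)$, statement (B) shows that
\begin{equation}\label{eq: two nulls}
WR_1\ \text{ and }\ WR_2\ \text{ are null.}
\end{equation}

We claim that $WAR_2=WX_1\bar X_2X_1R_2$ is null. Apply \eqref{eq: skein} to the triple \eqref{eq: S1} at the letter $\bar X_2$. It then suffices to show that
\[
WX_1X_2X_1R_2\qquad\text{and}\qquad WX_1X_1R_2
\]
are null. The first word is equivalent to $WX_2X_1X_2R_2$, which contains $X_2R_2$, so it is null by Lemma \ref{lem: basic}(2). By \eqref{eq: clasp} and \eqref{eq: two nulls}, the second word is equivalent to $WR_2$, so it is null too. This proves the claim.

The relation $\bar X_2X_1X_2=X_1X_2\bar X_1$ gives an isotopy from $AX_2X_2$ to $X_1X_1B$. Therefore
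\[
WA\ \sim\ WAX_2X_2\ \sim\ WX_1X_1B\ \sim\ WB .
\]
The first step is the clasp rule, which applies by the claim. The last step is the clasp rule, which applies by \eqref{eq: two nulls}.

{\bf Case 4}. Suppose $j\ge i+2$ and $\{i,j\}$ is a chord. By Lemma \ref{lem: descent} there is a descent $k$ with $i<k<j$. Neither $\{i,k\}$ nor $\{k,j\}$ is a chord, so Cases 1--3 apply to both pairs. This completes the proof of (A).

\medskip
\noindent{\bf Proof of (B).} By (A), we may choose the descent at which $W$ ends. If the chords through $i$ and $i+1$ are linked, choose $W$ to end with $Y_i=X_i$. Then $WR_i$ contains $X_iR_i$, and it is null by Lemma \ref{lem: basic}(2).

Now suppose these chords are not linked. Then $\mu(i)<i$ or $\mu(i+1)>i+1$. If $\mu(i)=i-1$, choose $W$ to end with $L_{i-1}$. If $\mu(i+1)=i+2$, choose $W$ to end with $L_{i+1}$. In both situations $WR_i$ contains a zigzag, and it is null by Lemma \ref{lem: basic}(2).

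In the remaining situation, Lemma \ref{lem: descent} gives a descent $j$ with $j\le i-2$ or $j\ge i+2$. Choose $W=W'\alpha$, where $\alpha$ is the letter at $j$. A planar isotopy moves the right cusp to the left of $\alpha$. The cusp then joins two adjacent positions of $\mu/j$ that do not form a chord. So the word is null by induction.
\end{proof}

We write $M_\mu$ for any reduced word for $\mu$. Set
\[
\zeta=t^{-1}q^{-1}+q,\qquad u=\frac{tq}{1-q^2}.
\]

\begin{prop}\label{prop: transition}
Let $\alpha$ be one of the letters $L_i,R_i,X_i$, and let $M_\mu\alpha V$ be a closed word. Then
\[
\br{M_\mu\alpha V}\le\sum w\,\br{M_{\mu'}V},
\]
where the sum is over the transitions $\mu\to\mu'$ at $\alpha$ allowed by Definition \ref{defn: ruling}. The weight $w$ is $\zeta$ for a switch, $u$ for a right cusp, and $1$ otherwise.
\end{prop}

\begin{proof}
We use Proposition \ref{prop: reduced}(A) throughout to choose $M_\mu$ conveniently. If $\alpha=L_i$, then $M_\mu L_i$ is a reduced word for $\mu'$.

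Let $\alpha=R_i$. If $\{i,i+1\}$ is a chord, then $M_\mu\sim M_{\mu'}L_i$, and Lemma \ref{lem: basic}(3) applies. If not, no transition is allowed, and the left side vanishes by Proposition \ref{prop: reduced}(B).

Let $\alpha=X_i$. If $\{i,i+1\}$ is a chord, no transition is allowed. Here we may take $M_\mu$ to end with $L_i$, so the left side vanishes by Lemma \ref{lem: basic}(2). Otherwise $i$ and $i+1$ lie on different chords, and there are four possibilities.
\begin{itemize}
\item \emph{Opposite signs, chords not linked.} Then $M_\mu X_i$ is a reduced word for $s_i\mu$.
\item \emph{Opposite signs, chords linked.} Then $M_\mu X_i\sim M_{s_i\mu}X_iX_i\sim M_{s_i\mu}$, by the clasp rule and Proposition \ref{prop: reduced}(B).
\item \emph{Equal signs, chords linked.} Then $M_\mu X_i\sim M_{s_i\mu}\bar X_iX_i\sim M_{s_i\mu}$, by the second Reidemeister move.
\item \emph{Equal signs, chords not linked.} Then $M_\mu\bar X_i$ is a reduced word for $s_i\mu$. The first inequality of \eqref{eq: skein}, applied to \eqref{eq: S1}, gives
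\[
\br{M_\mu X_iV}\le\br{M_{s_i\mu}V}+\zeta\,\br{M_\mu V}.
\]
\end{itemize}
The last possibility is exactly the one in which Definition \ref{defn: ruling} allows a switch.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm: inequality}]
Write the front as $\alpha_1\cdots\alpha_m$. Starting from the empty state, apply Proposition \ref{prop: transition} to each letter in turn. The sequences of allowed transitions are precisely the oriented normal rulings. Each sequence ends with the empty word, for which $\br{\emptyset}=1$. Hence
\[
\br{\Lambda}\le\sum_\rho\zeta^{s(\rho)}u^{c}=\sum_\rho\,(tq)^{c-s(\rho)}\,\frac{(1+tq^2)^{s(\rho)}}{(1-q^2)^c}.
\]
In particular, $\br{\Lambda}=0$ if there is no oriented normal ruling.

Conversely, suppose there is one. Set $a=q^{-N}$ and $z=q^{-1}-q$, and expand in Laurent series in $q$. By \eqref{eq: Euler}, the HOMFLY bound and Theorem \ref{thm: Rutherford},
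\[
\br{\Lambda}_N\big|_{t=-1}=(-1)^{\tb(\Lambda)}\sum_\rho z^{-\chi(\rho)}+O(q^{N-C})
\]
for some $C$ independent of $N$. The sum is a non-zero series, so some fixed power of $q$ occurs in $\br{\Lambda}_N$ for all large $N$. By Lemma \ref{lem: basic}(1), only finitely many powers of $t$ can accompany it. Thus $\br{\Lambda}\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: sN}]
Write $\tb=\tb(\Lambda)$, and put
\[
k_N=s_N(\Lambda)-(N-1)(\tb+1).
\]
By Theorem \ref{thm: Lobb}, the monomial $(tq)^{-\tb}q^{k_N}$ occurs in $\br{\Lambda}_N$. By Lemma \ref{lem: basic}(1), the integers $k_N$ are bounded below. By hypothesis, $k_N\le0$ for infinitely many $N$. So some value $k\le0$ is taken infinitely often, and $(tq)^{-\tb}q^{k}$ occurs in $\br{\Lambda}$.

By Theorem \ref{thm: inequality}, there are an oriented normal ruling $\rho$ and integers $r,m\ge0$ with
\[
(tq)^{-\tb}q^{k}=(tq)^{\chi(\rho)}\,(tq^2)^{r}\,q^{2m}.
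\]
Comparing exponents gives $-\tb=\chi(\rho)+r$ and $k=r+2m$. Since $k\le0$, we get $r=m=0$. Hence $\chi(\rho)=-\tb$, and $\rho$ has genus $\frac12(\tb+1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
By Theorem \ref{thm: Lobb}, for every $N$ we have
\[
s_N(\Lambda)\le2(N-1)g_4(\Lambda)=(N-1)(\tb(\Lambda)+1).
\]
So Theorem \ref{thm: sN} gives an oriented normal ruling of genus $g_4(\Lambda)$, and Theorem \ref{thm: Fuchs} gives the augmentation.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: ribbon}]
Let $\Lambda_0$ and $\Lambda_1$ be representatives of $K_0$ and $K_1$ with maximal $\tb$, and put $d=\tb(\Lambda_1)-\tb(\Lambda_0)$. By Theorems \ref{thm: Rutherford} and \ref{thm: inequality}, we have $\br{\Lambda_0}\ne0$. A ribbon concordance induces a bigraded injection $H_N(K_0)\to H_N(K_1)$ by \cite{Kan}. Hence
\[
\br{\Lambda_0}_N\le(tq^N)^{d}\,\br{\Lambda_1}_N .
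\]
If $d>0$, then Lemma \ref{lem: basic}(1) gives $\br{\Lambda_0}=0$, a contradiction. If $d=0$, then $\br{\Lambda_1}\neq0$. So $\Lambda_1$ has an oriented normal ruling by Theorem \ref{thm: inequality}, and it attains the HOMFLY bound by Theorem \ref{thm: Rutherford}.
\end{proof}

\end{document}
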